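\documentclass[a4paper,12pt]{article}
\usepackage[width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}

\title{A switching lemma for percolation\\ and gluing in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a switching lemma for Bernoulli bond percolation on an arbitrary graph, valid up to universal constants. It implies that the two-point function obeys the domination principle of potential theory, as a Green function does. From this we derive a Russo-Seymour-Welsh inequality on $\Z^d$ for every $d$. At criticality, for a positive proportion of the scales $n$, two boxes of size $n$ at distance $kn$ are connected with probability at least $c^k$. Below criticality, the susceptibility is carried by distances of the order of the correlation length or less, with no logarithmic loss.
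\end{abstract}

\section*{Introduction}

Russo-Seymour-Welsh (RSW) theory \cite{Rus,SW} turns information on short connections into lower bounds on long ones, at a cost that does not depend on the scale. In the plane it is now well understood. Bollob\'as and Riordan \cite{BR} proved a version for Voronoi percolation along a sequence of scales, and Tassion \cite{Tas} obtained it at all scales. K\"ohler-Schindler and Tassion \cite{KST} then showed that symmetry and positive association are enough. Cardy's formula for Voronoi percolation has recently been announced \cite{OAI1}.

All these RSW arguments glue paths by forcing them to intersect. This is impossible in dimension $d\ge3$, where gluing has remained a basic obstacle even for Bernoulli percolation. The Harris inequality joins two paths at a prescribed vertex, but the cost is polynomial in the scale \cite{Cer,BD}.

There was much progress on this question in 2026. Write $\tau(x,y)=\PP[x\lr y]$. The inequality
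\begin{equation}\label{eq:KN}
\tau(a,b)\ge \PP[a\lr A]\,\min_{x\in A}\tau(x,b),
\end{equation}
conjectured by Kozma and Nitzan \cite{KN}, has been proved \cite{Led,OAI2}, and it implies that there is no infinite cluster at $p_c$. Feng \cite{Fen} found a version in which points are replaced by paths, and deduced that the critical one-arm probability decays polynomially; see also Demin \cite{Dem}. Guo, Li and Zeng \cite{GLZ} used it to obtain estimates up to constants on $\Z^3$. Their argument rests on the fact that in three dimensions every long path is easy to hit, which is false in high dimensions. For $d\ge11$, sharp estimates come from the lace expansion \cite{FH,CH}. For $4\le d\le10$, we know of no earlier scale-independent lower bound on the probability to connect two prescribed distant boxes.

For the Ising model, gluing is provided by the switching lemma \cite{GHS,Aiz}. It expresses $\langle\sigma_a\sigma_x\rangle\langle\sigma_x\sigma_b\rangle/\langle\sigma_a\sigma_b\rangle$ as the probability that $x$ belongs to a random cluster joining $a$ to $b$. Our main result is a substitute for percolation. For a set of vertices $S$, put $\psi_S(x)=\PP[x\lr S]$. For a function $\nu\ge0$, put $\tau\nu(x)=\sum_y\tau(x,y)\nu(y)$.

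\begin{theorem}\label{thm:main}
Consider independent bond percolation, with arbitrary edge probabilities, on a countable graph. Let $a,b$ be two vertices and let $C_0=6\cdot10^6$.
\begin{description}
\item[{1. [Switching lemma]}] Assume that the graph is finite. With extra randomness, one can define on the event $\{a\lr b\}$ a set $\Gamma\ni a,b$, connected by open edges, such that for every $x$,
\[
\tau(a,x)\tau(x,b)\ \le\ \EE\big[\psi_\Gamma(x)^2;\,a\lr b\big]\ \le\ 72\,\tau(a,x)\tau(x,b).
\]
\item[{2. [Gluing inequality]}] For every finitely supported $f\ge0$,
\[
\Big(\sum_x\tau(a,x)f(x)\tau(x,b)\Big)^2\le C_0\,\tau(a,b)\sum_{x,y}\tau(a,x)f(x)\tau(x,y)f(y)\tau(y,b).
\]
\item[{3. [Domination principle]}] Let $\nu,\rho\ge0$. If $\tau\nu\le\tau\rho$ on the support of $\nu$, then $\tau\nu\le C_0\,\tau\rho$ everywhere.
\end{description}
\end{theorem}

To compare with \eqref{eq:KN}, take $\nu$ supported in $A$, with $\tau\nu\le1$ on $A$. Item 3 gives
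\[
\tau(a,b)\ge C_0^{-1}\,\tau\nu(a)\,\min_{x\in A}\tau(x,b).
\]
Suppose that $A$ is a box of size $n$ at distance of order $n$ from $a$. At criticality the factor $\PP[a\lr A]$ in \eqref{eq:KN} decays polynomially in $n$, whereas we will see that $\tau\nu(a)$ can be of order one.

We now turn to $\Z^d$. Let $|\cdot|$ be the supremum norm, and set $\Lambda_n=\{x\in\Z^d:|x|\le n\}$ and $\chi_n=\sum_{x\in\Lambda_n}\tau(0,x)$. We write $\tau_D$ for the two-point function of percolation restricted to $D$. The next theorem is an RSW inequality. Its hypothesis concerns one short step in an unspecified direction, and its conclusion allows any prescribed route.

\begin{theorem}\label{thm:rsw}
For every $d\ge2$ there exists $c=c(d)>0$ such that the following holds for every $p$. Let $n\ge1$, $2n\le m\le\infty$ and $\delta>0$ satisfy
\begin{equation}\label{eq:H}
\sum_{x\in\Lambda_{2n}\setminus\Lambda_n}\tau_{\Lambda_m}(0,x)\ \ge\ \delta\chi_n .
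\end{equation}
Let $z_0,\dots,z_k$ be a nearest-neighbour path in $n\Z^d$. Set $B_i=z_i+\Lambda_{2n}$ and $D=\bigcup_i(z_i+\Lambda_{m+2n})$. Then
\[
\PP[B_0\lr B_k\text{ in }D]\ge(c\delta)^{2k+2},
\]
and for every $b\in D$,
\[
\min_{x\in B_0}\tau_D(x,b)\ge(c\delta)^k\min_{x\in B_k}\tau_D(x,b).
\]
\end{theorem}

The following consequences hold without any hypothesis. For $0<p<p_c$, let $\chi(p)$ be the expected size of the cluster of the origin. Let $\xi(p)$ be the correlation length, defined by $\tau(0,ne_1)=e^{-(1+o(1))n/\xi(p)}$.

\begin{theorem}\label{thm:cons}
Consider bond percolation on $\Z^d$, $d\ge2$.
\begin{description}
\item[{1. [Critical gluing]}] Let $p=p_c$. There exist $c=c(d)>0$ and a set of integers $j$ of lower density at least $1/(5d)$ such that, for $n=2^j$ and all $z,b\in\Z^d$,
\[
\PP[\Lambda_{3n}\lr z+\Lambda_{3n}]\ge c^{1+|z|/n}
\quad\text{and}\quad
\tau(z,b)\ge c^{1+|z|/n}\min_{x\in\Lambda_{2n}}\tau(x,b).
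\]
\item[{2. [Near-critical decay]}] For all $0<p<p_c$ and $r\ge0$,
\[
\sum_{x:\,x_1\ge r}\tau(0,x)\ \le\ C_0\,\chi(p)\,e^{-r/\xi(p)}.
\]
\end{description}
\end{theorem}

\begin{description}
\item[Remark 1.] We do not prove the full RSW conjecture, namely that at $p_c$ the box $[0,\lambda s]\times[0,s]^{d-1}$ is crossed lengthwise with probability at least $c(\lambda)$ for all $s$. Item 1 of Theorem~\ref{thm:cons} is weaker in two ways: it does not cover all scales, and the connection is not confined to a tube. Theorem~\ref{thm:rsw} reduces the conjecture to \eqref{eq:H}, for all $n$, with $m=Kn$ and fixed $K,\delta$. It then gives the lower bound $c^\lambda$ (see Section~\ref{sec:cons}). This hypothesis follows from \cite[Theorem 1.1]{GLZ} for $d=3$, a result that relies on a companion paper in preparation. It follows from \cite{FH,CH} for $d\ge11$. For $4\le d\le10$ it is open.

\item[Remark 2.] In Item 2 of Theorem~\ref{thm:cons}, the rate is exact and the constant depends neither on $p$ nor on $d$. It follows that
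\[
\sum_x|x|^2\tau(0,x)\le 4dC_0\,\xi(p)^2\chi(p),
\qquad
\chi(p)\le2\sum_{|x|\le C\xi(p)}\PP_{p_c}[0\lr x],
\]
with $C=\log(4dC_0)$. So the second-moment correlation length is $O(\xi)$, and one half of Fisher's scaling relation holds up to constants. The classical bound $\tau(0,x)\le e^{-|x|/\xi}$ gives these statements only with $\xi\log\xi$ in place of $\xi$. To our knowledge, the logarithm had been removed only in the plane and in high dimensions \cite{Har,HMS}.

\item[Remark 3.] Feng's inequality is an essential input. The idea of stopping a depth-first search and completing it twice, independently, is due to Gladkov \cite{Gla}. The case $\Phi=1$, $k=0$ of Lemma~\ref{lem:split} is close to the argument behind his three-point inequality. The new steps are the exact identity of Lemma~\ref{lem:id}, the resulting lower bound, and the second moment estimate. For Markov chains, second moments and capacities are related in a similar way in \cite{BPP}. Scales are selected as in \cite{ADC}, by a pigeonhole argument on $\chi_n$. Reversed Simon-Lieb inequalities in high dimensions are proved in \cite{PS}.
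\end{description}

\section{Bernoulli percolation}

\subsection{Definitions and notation}\label{sec:def}

\paragraph{General notation.}
Edges are open independently of each other, and $\omega$ denotes the configuration. All paths are self-avoiding, and may have length zero. For a path $\gamma=(v_0,\dots,v_l)$ we write $\gamma^{\le k}=(v_0,\dots,v_k)$, and $\psi_\gamma$ refers to the set of vertices of $\gamma$. For a random path $\Gamma$, the quantity $\psi_\Gamma(x)$ is the deterministic function $\gamma\mapsto\psi_\gamma(x)$ evaluated at $\Gamma$.

\paragraph{Reduction to degree three.}
Given a finite graph, discard the loops and replace each vertex $v$ by a path $I_v$ with $\deg(v)+3$ vertices. Attach the original edges at $v$ to distinct vertices of $I_v$. At an unused vertex of $I_v$, attach a new leaf, called the \emph{test leaf} of $v$. At unused vertices of $I_a$ and $I_b$, attach two more leaves, which we call $a$ and $b$ from now on. All new edges are open with probability one. This operation preserves connections.

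Until the end of Section~\ref{sec:main}, and unless stated otherwise, the graph is therefore finite and simple, with degrees at most three. The letters $a,b,x,y$ denote leaves, and $a$, $b$, $x$ are distinct.

\paragraph{Depth-first search.}
Independently of $\omega$, give each vertex an independent uniform ordering of its edges. We explore the cluster of $a$ with a stack, which initially contains only $a$. At each step, examine the first unexamined edge of the top vertex. If it is open and its other endpoint has not been discovered, that endpoint is \emph{discovered} and put on top of the stack. When the top vertex has no unexamined edge, remove it from the stack.

Consider the moment at which a vertex $z$ is discovered. We denote by
\begin{itemize}
\item $\Gamma_z$ the stack, which is an open path from $a$ to $z$;
\item $U_z$ the set of unexamined edges;
\item $\cH_z$ the history, which consists of all the orderings and the states of the examined edges.
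\end{itemize}
Given $\cH_z$, the edges of $U_z$ are independent and have their original laws. We use three elementary properties of the search.
\begin{description}
\item[(S1)] When $z$ is discovered, every other discovered vertex has at most one edge in $U_z$, and has none unless it is on the stack. A discovered leaf other than $a$ has none. Every examined edge has a discovered endpoint, and two if it is open.
\item[(S2)] Suppose that, when $z$ is discovered, there is an open path from $z$ to $w$ whose other vertices are undiscovered. Then $w$ is discovered before $z$ leaves the stack, so $\Gamma_z$ is an initial segment of $\Gamma_w$.
\item[(S3)] Suppose that $\Gamma_b$ starts with $(v_0,\dots,v_i)$ and $v_i\ne b$. Call an edge $v_iw$ \emph{viable} if it is open and $w$ is connected to $b$ outside $\{v_0,\dots,v_i\}$. Then $\Gamma_b$ continues along the first viable edge in the ordering at $v_i$.
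\end{description}
For (S1), note that a stack vertex below the top has had its edges along the stack examined. Properties (S2) and (S3) hold because a vertex that has left the stack has no open edge to an undiscovered vertex.

\subsection{External ingredients}

\paragraph{Feng's inequality.}
By (S3), given $\omega$, the path $\Gamma_b$ is built by choosing at each step a uniform viable edge. This is the random path of \cite[Section 2]{Fen}. Feng proves that on a finite simple graph with degrees at most three, for distinct leaves $a,b,x$ and any path $\gamma$ with $\PP[\Gamma_b=\gamma]>0$,
\[
\PP[a\not\lr x\mid\Gamma_b=\gamma]\le\big(1-\psi_\gamma(x)\big)^{1/3}.
\]
See the proof of Theorem 2 in \cite{Fen}; the statement is also recorded in \cite[Lemma 2.1]{GLZ}.

\begin{proposition}\label{prop:feng}
If $\PP[\Gamma_b=\gamma]>0$, then
\[
\tfrac13\,\psi_\gamma(x)\le\PP[a\lr x\mid\Gamma_b=\gamma]\le\psi_\gamma(x).
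\]
\end{proposition}

\begin{proof}
The lower bound follows from Feng's inequality. For the upper bound, condition on the orderings and on $\gamma$ being open. By (S3), the event $\{\Gamma_b=\gamma\}$ is then decreasing in the remaining edges. The event $\{a\lr x\}$ coincides with $\{x\lr\gamma\}$, which is increasing and depends only on these edges. The Harris inequality concludes.
\end{proof}

\paragraph{Classical facts.}
We use the Harris and BK inequalities, and the following two bounds on $\Z^d$. For $0<p<p_c$,
\begin{equation}\label{eq:apriori}
\tau(0,x)\le e^{-|x|/\xi(p)};
\end{equation}
see \cite[Section 6.2]{Gri}. At $p_c$, for every $r\ge1$,
\begin{equation}\label{eq:ham}
\sum_{|x|=r}\tau(0,x)\ge\frac1{2d};
\end{equation}
see \cite{DT}.

\subsection{Organization of the proof of Theorem~\ref{thm:main}}

\begin{description}
\item[Step 1: switching.] In Section~\ref{sec:switch} we take a connection from $a$ to $x$ and an independent connection from $x$ to $b$. We run the search in the first configuration until the examined edges separate $x$ from $b$ in the second. This writes $\tau(a,x)\tau(x,b)$ as an expectation on the event $\{a\lr b\}$.
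\item[Step 2: second moment.] In Section~\ref{sec:main} we attach to each connection from $a$ to $b$ a random weight $h(x)^2$, which plays the role of the time spent at $x$ by a random walk. We bound the first two moments of $\sum_xf(x)h(x)^2$ and apply the Cauchy-Schwarz inequality.
\end{description}

\section{Switching along a depth-first search}\label{sec:switch}

For a vertex $z$, let $\cD_z$ be the event that
\begin{itemize}
\item $z$ is discovered,
\item there is an open path from $x$ to $b$ with all its edges in $U_z$, and
\item every such path visits $z$.
\end{itemize}
By (S1), a path from $x$ to $b$ in $U_z$ visits no discovered vertex other than $z$. Indeed, each interior vertex has two edges in $U_z$, and each endpoint is a leaf whose edge is in $U_z$.

\begin{lemma}\label{lem:id}
The events $\cD_z$ are disjoint. Let $\Phi\ge0$ be a function of paths, and set $M_z=\EE[\Phi(\Gamma_x)\one_{a\lr x}\mid\cH_z]$ when $z$ is discovered. Then
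\begin{equation}\label{eq:id}
\tau(x,b)\;\EE[\Phi(\Gamma_x);\,a\lr x]=\EE\Big[\sum_z\one_{\cD_z}M_z\Big].
\end{equation}
\end{lemma}

\begin{proof}
Let $z_0=a,z_1,\dots,z_N$ be the vertices discovered in $\omega$, in order. Let $\omega'$ be any configuration. Define $\cD'_z$ in the same way as $\cD_z$, with the search run in $\omega$ but the paths from $x$ to $b$ open in $\omega'$. Let $g_j$ be the indicator that $U_{z_j}$ contains an $\omega'$-open path from $x$ to $b$. The sequence $(g_j)$ is nonincreasing, and $g_0$ is the indicator of $\{x\lr b\text{ in }\omega'\}$.

Every edge examined between the discoveries of $z_j$ and $z_{j+1}$ has an endpoint in $\{z_0,\dots,z_j\}$. By the observation preceding the lemma, the paths from $x$ to $b$ in $U_{z_{j+1}}$ are therefore exactly the paths from $x$ to $b$ in $U_{z_j}$ that avoid $z_j$. Hence
\[
\one_{\cD'_{z_j}}=g_j-g_{j+1}\quad(j<N),\qquad \one_{\cD'_{z_N}}\le g_N .
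\]
Taking $\omega'=\omega$ shows that the events $\cD_z$ are disjoint.

Now let $\omega'$ be an independent copy of $\omega$. If $a\lr x$ in $\omega$, then the edge of $x$ belongs to the complement of $U_{z_N}$, so $g_N=0$. Thus
\[
\Phi(\Gamma_x)\one_{a\lr x}\,\one_{x\lr b\text{ in }\omega'}=\sum_z\Phi(\Gamma_x)\one_{a\lr x}\,\one_{\cD'_z}.
\]
Take expectations. Given $\cH_z$, the event $\cD'_z$ is independent of $\omega$ and has the same probability as $\cD_z$. So the term of index $z$ has expectation $\EE[\one_{\cD_z}M_z]$.
\end{proof}

\begin{lemma}\label{lem:glue}
We have $\tau(a,x)\tau(x,b)\le\EE[\psi_{\Gamma_b}(x)^2;\,a\lr b]$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:id} with $\Phi=1$. On $\cD_z$, both $x$ and $b$ are undiscovered when $z$ is discovered. By (S2), both are connected to $a$, and $\Gamma_z$ is an initial segment of $\Gamma_b$.

Fix a history $\cH_z$ in which $x$ is undiscovered. If $a\lr x$, follow an open path from $x$ to $a$ until it first meets a discovered vertex. By (S1), this portion lies in $U_z$ and ends on the stack. Hence $M_z\le\psi_{\Gamma_z}(x)$, and on $\cD_z$ this is at most $\psi_{\Gamma_b}(x)$. Since the events $\cD_z$ are disjoint,
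\[
\tau(a,x)\tau(x,b)\le\EE[\psi_{\Gamma_b}(x);\,a\lr b,\ a\lr x].
\]
Condition on $\Gamma_b$ and use the upper bound of Proposition~\ref{prop:feng}.
\end{proof}

For the reverse inequality we stop the search at $b$. On $\{a\lr b\}$, write $\Gamma_b=(v_0,\dots,v_l)$. Let $J(x)$ be the largest $i$ such that $x$ is joined to $v_i$ by an open path in $U_b$, and leave it undefined if there is no such $i$. Set
\[
h_i(x)=\PP[J(x)=i\mid\cH_b],\qquad h(x)=\sum_ih_i(x).
\]
By (S1), $J(x)$ is defined if and only if $x$ is discovered after $b$. Since the edges of $U_b$ have their original law given $\cH_b$, we have for every $k$
\begin{equation}\label{eq:hpsi}
\sum_{i\le k}h_i(x)\le\psi_{\Gamma_b^{\le k}}(x).
\end{equation}

\begin{lemma}\label{lem:split}
Let $\Phi\ge0$ be a function of paths that does not decrease when a path is extended. Let $k\in\{0,\dots,l\}$ be a function of $\cH_b$. Then
\[
\EE\Big[\Phi(\Gamma_b^{\le k})\Big(\sum_{i\ge k}h_i(x)\Big)^2;\,a\lr b\Big]\le2\,\tau(x,b)\,\EE[\Phi(\Gamma_x);\,a\lr x].
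\]
\end{lemma}

\begin{proof}
We bound the right side of \eqref{eq:id} from below, in two steps.

We first claim that $\cD_{v_i}$ occurs on $\{a\lr b,\ J(x)=i\}$. Following an open path from $x$ to $v_i$ in $U_b$, and then $(v_i,\dots,v_l)$, gives an open path from $x$ to $b$ in $U_{v_i}$. Conversely, take any such path, and consider its first vertex that is discovered no later than $b$. By (S1), this vertex is some $v_j$, and it is joined to $x$ in $U_b$. So $j\le i$. The vertices $v_0,\dots,v_{i-1}$ are discovered before $v_i$, so they lie on no path from $x$ to $b$ in $U_{v_i}$. Hence $j=i$, which proves the claim.

The variables $M_{v_i}$ are functions of $\cH_b$. Lemma~\ref{lem:id} and the claim therefore give
\begin{equation}\label{eq:low}
\tau(x,b)\,\EE[\Phi(\Gamma_x);\,a\lr x]\ge\EE\Big[\sum_ih_i(x)M_{v_i};\,a\lr b\Big].
\end{equation}

Next, we claim that for $i\ge k$,
\begin{equation}\label{eq:M}
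M_{v_i}\ge\Phi(\Gamma_b^{\le k})\sum_{j=k}^ih_j(x).
\end{equation}
Fix a value of $\cH_b$. It determines $k$, the path $(v_0,\dots,v_l)$, the set $U=U_b$ and the earlier history $\cH_{v_i}$. Let $\mathcal E$ be the event that $x$ is joined to one of $v_k,\dots,v_i$ by an open path in this fixed set $U$. Since $U\subset U_{v_i}$, the probability of $\mathcal E$ given only $\cH_{v_i}$ is its unconditional probability, which is at least $\sum_{j=k}^ih_j(x)$.

Consider any configuration in $\mathcal E$ with this history $\cH_{v_i}$. It contains an open path in $U$ from some $v_j$, $k\le j\le i$, to $x$. By (S1), the other vertices of this path are undiscovered in the fixed history $\cH_b$. In particular they are undiscovered when $v_j$ is discovered. By (S2), $a\lr x$ and $\Gamma_x$ extends $(v_0,\dots,v_j)$, so that $\Phi(\Gamma_x)\ge\Phi(v_0,\dots,v_k)$. This proves \eqref{eq:M}.

Insert \eqref{eq:M} in \eqref{eq:low}, and use $\sum_{k\le j\le i}h_i(x)h_j(x)\ge\frac12\big(\sum_{i\ge k}h_i(x)\big)^2$.
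\end{proof}

\begin{lemma}\label{lem:order}
If $\PP[\Gamma_b=\gamma]>0$, then $\EE[h(x)\mid\Gamma_b=\gamma]\ge\psi_\gamma(x)/6$.
\end{lemma}

\begin{proof}
The left side is the conditional probability that $x$ is discovered after $b$. By Proposition~\ref{prop:feng}, it suffices to show that, on $\{\Gamma_b=\gamma\}$, this is at least as likely as $x$ being discovered before $b$.

Fix $\omega$, and suppose that the orderings are such that $x$ is discovered before $b$. The paths $\Gamma_x$ and $\Gamma_b$ share an initial segment, which ends at a vertex $z$. They leave $z$ through two different edges $e$ and $e'$ respectively, and $e$ precedes $e'$. By (S3), the edge $e$ is not viable for $b$.

It follows that $e'$ is not viable for $x$. Otherwise, outside the common segment, the far endpoints of $e$ and $e'$ would both be connected to $x$, and $e$ would be viable for $b$. By (S3) again, reversing the ordering at $z$ changes neither $\Gamma_x$ nor $\Gamma_b$. After this reversal, $b$ is discovered before $x$. The vertex $z$ can be read from the two paths, so this map on orderings is injective. As the orderings are uniform, the result follows.
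\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Lemma~\ref{lem:order} and Jensen's inequality give $\EE[h(x)^2;\,a\lr b]\ge\frac1{36}\EE[\psi_{\Gamma_b}(x)^2;\,a\lr b]$. We combine this with Lemma~\ref{lem:glue}, and with Lemma~\ref{lem:split} for $\Phi=1$ and $k=0$:
\begin{equation}\label{eq:chain}
\tau(a,x)\tau(x,b)\le\EE[\psi_{\Gamma_b}(x)^2;\,a\lr b]\le36\,\EE[h(x)^2;\,a\lr b]\le72\,\tau(a,x)\tau(x,b).
\end{equation}
This proves Item 1. Indeed, let $\Gamma$ be the set of original vertices $v$ such that $\Gamma_b$ meets $I_v$, and apply \eqref{eq:chain} to the test leaves.

For Item 2 we need the joint moment of $h(x)^2$ and $h(y)^2$. The difficulty is that $x$ and $y$ may be attached to $\Gamma_b$ in an interlaced way. We separate their attachments by cutting $\Gamma_b$ at a median.

\begin{lemma}\label{lem:second}
For any two test leaves $x,y$, possibly equal,
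\[
\EE[h(x)^2h(y)^2;\,a\lr b]\le2304\,\big(\tau(a,x)\tau(x,y)\tau(y,b)+\tau(a,y)\tau(y,x)\tau(x,b)\big).
\]
\end{lemma}

\begin{proof}
Let $k_x$ be the largest $k\in\{0,\dots,l\}$ such that $\sum_{i\ge k}h_i(x)\ge h(x)/2$. Then also $\sum_{i\le k_x}h_i(x)\ge h(x)/2$. Define $k_y$ in the same way. Both are functions of $\cH_b$.

Set $\Phi(\gamma)=\psi_\gamma(x)^2$, which does not decrease when $\gamma$ is extended. On $\{k_x\le k_y\}$, Equation~\eqref{eq:hpsi} gives $h(x)^2\le4\,\Phi(\Gamma_b^{\le k_y})$. Therefore
\[
h(x)^2h(y)^2\,\one_{k_x\le k_y}\le16\,\Phi(\Gamma_b^{\le k_y})\Big(\sum_{i\ge k_y}h_i(y)\Big)^2 .
\]
By Lemma~\ref{lem:split}, applied to the leaf $y$,
\[
\EE[h(x)^2h(y)^2;\,a\lr b,\ k_x\le k_y]\le32\,\tau(y,b)\,\EE[\psi_{\Gamma_y}(x)^2;\,a\lr y].
\]
The last expectation is at most $72\,\tau(a,x)\tau(x,y)$. For $x\ne y$ this is \eqref{eq:chain} with $y$ in place of $b$, and for $x=y$ it is obvious. The event $\{k_y\le k_x\}$ gives the other term.
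\end{proof}

\begin{proof}[Proof of Item 2]
For a finite graph, view $f$ as a function on the test leaves and set
\[
Z=\one_{a\lr b}\sum_xf(x)h(x)^2 .
\]
By \eqref{eq:chain} and Lemma~\ref{lem:second},
\begin{align*}
\EE[Z]&\ge\frac1{36}\sum_x\tau(a,x)f(x)\tau(x,b),\\
\EE[Z^2]&\le4608\sum_{x,y}\tau(a,x)f(x)\tau(x,y)f(y)\tau(y,b).
\end{align*}
We conclude using $\EE[Z]^2\le\tau(a,b)\,\EE[Z^2]$ and $36^2\cdot4608\le C_0$. A countable graph is treated by exhaustion with finite subgraphs.
\end{proof}

\begin{proof}[Proof of Item 3]
We work on the original graph. Set $u=\tau\rho$ and fix a vertex $a$. We may assume that $u(a)<\infty$. The Harris inequality gives $u(a)\ge\tau(a,x)u(x)$, so $u(x)<\infty$ whenever $\tau(a,x)>0$. Restricting $\nu$ to a subset of its support preserves the hypothesis. By monotone convergence, we may thus assume that $\nu$ has finite support and that $u$ is finite there. On this support we also have $u\ge\tau\nu\ge\nu>0$.

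Set $f=\nu/u$ on the support of $\nu$, and $f=0$ elsewhere. Take square roots in Item 2, multiply by $\rho(b)$ and sum over $b$. Since $fu=\nu$, the Cauchy-Schwarz inequality gives
\[
\tau\nu(a)^2\le C_0\,u(a)\sum_x\tau(a,x)f(x)\,\tau\nu(x).
\]
By hypothesis, $f(x)\,\tau\nu(x)\le\nu(x)$ for all $x$. So the last sum is at most $\tau\nu(a)$, and $\tau\nu(a)\le C_0u(a)$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:rsw} and \ref{thm:cons}}\label{sec:cons}

We start with two standard estimates. For finite sets $A,B\subset D\subset\Z^d$, put
\[
S_D(A,B)=\sum_{x\in A,\,y\in B}\tau_D(x,y)=\EE\sum_{\mathcal C}|\mathcal C\cap A|\,|\mathcal C\cap B|,
\]
where $\mathcal C$ runs over the clusters in $D$. The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:cs}
S_D(A,B)^2\le S_D(A,A)\,S_D(B,B).
\end{equation}

\begin{lemma}\label{lem:std}
For all integers $k,n\ge1$, we have $\chi_{kn}\le(2k+1)^d\chi_n$. For all finite nonempty sets $A,B\subset D$,
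\[
\PP[A\lr B\text{ in }D]\ge\frac{S_D(A,B)^2}{3\,S_D(A,A)\,S_D(B,B)}.
\]
\end{lemma}

\begin{proof}
Let $Q=\{0,\dots,n-1\}^d$. The set $Q+\Lambda_{kn}$ is tiled by $(2k+1)^d$ translates of $Q$. By \eqref{eq:cs} and translation invariance,
\[
n^d\chi_{kn}\le S_{\Z^d}(Q,Q+\Lambda_{kn})\le(2k+1)^dS_{\Z^d}(Q,Q)\le(2k+1)^dn^d\chi_n .
\]

Let $X$ be the number of pairs in $A\times B$ that are connected in $D$. Suppose that $x\lr y$ and $x'\lr y'$. Consider the symmetric difference of the edge sets of two open paths realizing these connections. It contains two edge-disjoint paths that match $x,y,x',y'$ in pairs, in one of the three possible ways. The BK inequality and \eqref{eq:cs} give
\[
\EE[X^2]\le2\,S_D(A,B)^2+S_D(A,A)\,S_D(B,B)\le3\,S_D(A,A)\,S_D(B,B).
\]
Finally, use $\PP[X>0]\ge\EE[X]^2/\EE[X^2]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rsw}]
For $1\le j\le d$ and $s\in\{-1,1\}^d$, define
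\[
W_{j,s}=\{w\in\Lambda_{2n}:\ s_jw_j>n,\ \text{and } s_iw_i\ge0\text{ for all }i\}.
\]
These $d2^d$ sets cover $\Lambda_{2n}\setminus\Lambda_n$, and they are images of each other under symmetries of $\Lambda_m$. By \eqref{eq:H}, each of them satisfies
\[
\sum_{w\in W_{j,s}}\tau_{\Lambda_m}(0,w)\ge\kappa\chi_n,\qquad\text{where }\kappa=\frac{\delta}{d2^d}.
\]

Let $x\in B_i$, or $x\in B_{i-1}$ if $i\ge1$. Choose the signs $s$ pointing from $x$ towards $z_i$. If $x\in B_i$, choose $j$ arbitrarily. Otherwise, let $j$ be the coordinate in which $z_{i-1}$ and $z_i$ differ; in this coordinate, $x$ is at distance between $2n$ and $3n$ from $z_i$. In both cases $x+W_{j,s}\subset B_i$. Since $x+\Lambda_m\subset D$, we obtain
\begin{equation}\label{eq:step}
\tau_D\one_{B_i}(x)\ge\kappa\chi_n .
\end{equation}
In the other direction, Lemma~\ref{lem:std} gives
\begin{equation}\label{eq:up}
\tau_D\one_{B_i}(x)\le\chi_{4n}\le9^d\chi_n\qquad\text{for }x\in B_i .
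\end{equation}

Let $\rho\ge0$ be finitely supported in $D$. Set $u=\tau_D\rho$ and $\mu_i=\min_{B_i}u$. For $1\le i\le k$, consider
\[
\nu=\frac{\mu_i}{9^d\chi_n}\,\one_{B_i}.
\]
By \eqref{eq:up}, $\tau_D\nu\le\mu_i\le u$ on $B_i$. The domination principle on the graph $D$ shows that $C_0u\ge\tau_D\nu$ everywhere. Evaluating on $B_{i-1}$ and using \eqref{eq:step}, we find
\[
\mu_{i-1}\ge c\delta\,\mu_i,\qquad\text{with }c=\frac1{d\,18^d\,C_0}.
\]
Thus $\mu_0\ge(c\delta)^k\mu_k$. For $\rho=\one_{\{b\}}$, this is the second inequality of the theorem.

Now take $\rho=\one_{B_k}$. By \eqref{eq:step}, $\mu_k\ge\kappa\chi_n$, and so
\[
S_D(B_0,B_k)\ge|\Lambda_{2n}|\,(c\delta)^k\kappa\chi_n .
\]
By \eqref{eq:up}, both $S_D(B_0,B_0)$ and $S_D(B_k,B_k)$ are at most $|\Lambda_{2n}|\,9^d\chi_n$. Since $\kappa/9^d=C_0c\delta$, Lemma~\ref{lem:std} gives
\[
\PP[B_0\lr B_k\text{ in }D]\ge\frac{C_0^2}3\,(c\delta)^{2k+2}\ge(c\delta)^{2k+2}.\qedhere
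\]
\end{proof}

\noindent\textbf{Comment.} We justify the reduction announced in Remark 1. Assume \eqref{eq:H} for all $n$, with $m=Kn$ and a fixed $\delta$. Let $\lambda\ge1$ and $s\ge2K+4$. Take $n=\lfloor s/(2K+4)\rfloor$, $z_i=ine_1$ and $k=\lceil\lambda s/n\rceil+4$. The set $D$ lies in a tube of width at most $s$, and a path from $B_0$ to $B_k$ in $D$ crosses a portion of length $\lambda s$ of this tube. As $k$ is at most a constant times $\lambda$, the crossing probability is at least $c^\lambda$, with $c=c(d,K,\delta)>0$. For smaller $s$, an open straight line gives a bound of the same form.

\begin{proof}[Proof of Theorem~\ref{thm:cons}]
Let $p=p_c$. Call $j$ \emph{good} if $\chi_{2^{j+1}}\ge\sqrt2\,\chi_{2^j}$, and let $G(N)$ be the number of good integers in $\{0,\dots,N-1\}$. By Lemma~\ref{lem:std}, the ratio $\chi_{2^{j+1}}/\chi_{2^j}$ never exceeds $5^d$. Together with \eqref{eq:ham}, this gives
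\[
\frac{2^N}{2d}\le\chi_{2^N}\le\chi_1\,2^{N/2}\,5^{dG(N)} .
\]
Hence
\[
\liminf_{N\to\infty}\frac{G(N)}N\ge\frac{\log2}{2d\log5}\ge\frac1{5d}.
\]

If $j$ is good, then \eqref{eq:H} holds for $n=2^j$, with $m=\infty$ and $\delta=\sqrt2-1$. Given $z$, let $z_0$ be a closest point of $n\Z^d$, so that $z\in B_0\subset z+\Lambda_{3n}$. Join $z_0$ to $z_k=0$ by a path in $n\Z^d$ with $k\le d(1+|z|/n)$ steps. Theorem~\ref{thm:rsw} gives both inequalities of Item 1.

Now let $0<p<p_c$, and write $\chi=\chi(p)$ and $\xi=\xi(p)$. For $r\in\Z$, set
\[
H_r=\{x:x_1\ge r\},\qquad g(r)=\chi^{-1}\,\tau\one_{H_r}(0).
\]
The function $g$ is nonincreasing. Let $r,s\ge0$ be integers, and take $\rho=\one_{H_{r+s}}$ and $\nu=g(s)\one_{H_r}$. For $x\in H_r$,
\[
\tau\nu(x)\le\chi\,g(s)\le\chi\,g(r+s-x_1)=\tau\rho(x).
\]
The domination principle, evaluated at the origin, gives
\[
g(r)\,g(s)\le C_0\,g(r+s).
\]
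By induction, $(g(r)/C_0)^k\le g(kr)/C_0$ for all $k\ge1$. On the other hand, \eqref{eq:apriori} shows that $g(kr)\le e^{-kr/\xi+o(k)}$ as $k\to\infty$. Taking $k$-th roots, we conclude that $g(r)\le C_0e^{-r/\xi}$. The bound for real $r$ follows by rounding up.
\end{proof}

\end{document}
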